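\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{THM}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{dfn}{Definition}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathscr O}
\newcommand{\sI}{\mathscr I}
\newcommand{\sL}{\mathscr L}
\newcommand{\sM}{\mathscr M}
\newcommand{\sW}{\mathscr W}
\newcommand{\cN}{\mathscr N}
\newcommand{\EExt}{\mathscr{E}xt}
\newcommand{\HHom}{\mathscr{H}om}
\newcommand{\p}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\tra}{{\mathrm t}}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\hh}{h}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\MI}{MI}

\begin{document}

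\title[Instanton moduli on Fano threefolds]{Existence and dimension of instanton moduli on Fano threefolds of Picard number one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the charges $k$ of rank-$2$ instanton bundles on every smooth Fano threefold of Picard number one, including the hyperelliptic ones. For each of these charges above the smallest, the moduli space has a generically smooth component of the expected dimension.

We then show that the dimension of the moduli space is $O(k^{3/2})$. This order is attained, for all large $k$, on every member of the eight classical families of rational Fano threefolds. On these threefolds the number of irreducible components tends to infinity with $k$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth complex Fano threefold whose Picard group is generated by an ample class $H_X$. Its index $i_X$ is defined by $K_X=-i_XH_X$. When $i_X=1$, its genus $g_X$ is defined by $H_X^3=2g_X-2$. Following \cite{Fae}, and \cite{Kuz} for $i_X=2$, an \emph{instanton} on $X$ is a stable bundle $F$ of rank $2$ with:
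\[
\det F\simeq\omega_X,\qquad \HH^1(X,F)=0.
\]
Its \emph{charge} $k$ is the second Chern class of the twist of $F$ having $c_1\in\{0,-1\}$. We write $\MI_X(k)$ for the moduli space of instantons of charge $k$, and $\delta$ for its expected dimension.

Faenzi \cite{Fae}, building on \cite{BF14}, constructed a generically smooth component of $\MI_X(k)$ of dimension $\delta$. For $i_X=1$ he assumed that $H_X$ is very ample and that some line of $X$ has normal bundle $\OO\oplus\OO(-1)$. Comaschi and Faenzi \cite{CF} removed the second assumption. The first one excludes the \emph{hyperelliptic} threefolds, namely the sextic double solids ($g_X=2$) and the double quadrics ($g_X=3$). On a general sextic double solid, the lowest charges occur among the ACM bundles studied by Vacca \cite{Vac}. Our first result needs no assumption on $X$.

\begin{THM}\label{A}
The space $\MI_X(k)$ is non-empty exactly for the values of $k$ below:
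\[
\begin{array}{l|c|c}
X & k & \delta\\ \hline\hline
i_X=4 & k\ge1 & 8k-3\\
i_X=3 & k\ge1 & 6k-6\\
i_X=2 & k\ge2 & 4k-3\\
i_X=1,\ H_X\text{ very ample} & 2k\ge g_X+2 & 2k-g_X-2\\
\text{sextic double solid} & k\ge3 & 2k-4\\
\text{double quadric} & k=2\text{ or }k\ge4 & 2k-5
\end{array}
\]
For each such $k$ other than the smallest, $\MI_X(k)$ has a generically smooth irreducible component of dimension $\delta$.
\end{THM}

The new cases are the last two rows. The smallest charge must be left out of the last sentence. Indeed, on a double quadric it gives $\delta=-1$, and on some threefolds of genus $3$ or $4$ it gives a nowhere reduced moduli space, see \cite{BF11}.

\medskip

Next, we ask how far this component is from being the whole space. It is suggested in \cite{Fae} that $\MI_X(k)$ might be smooth and irreducible for general $X$. The same paper reports an argument of Langer casting doubt on this for the quadric. Here is our second result.

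\begin{THM}\label{B}
There are constants $c,c'>0$, depending only on $X$, with the following properties.
\begin{enumerate}[i)]
\item Every Zariski tangent space of $\MI_X(k)$ has dimension at most $c'k^{3/2}$.
\item Let $X$ be $\p^3$, a quadric, a Del Pezzo threefold of degree $4$ or $5$, or a prime Fano threefold of genus $7$, $9$, $10$ or $12$. Then, for all $k\gg0$:
\[
ck^{3/2}\le\dim\MI_X(k)\le c'k^{3/2},
\]
and $\MI_X(k)$ has at least $c\log k$ irreducible components of pairwise different dimensions.
\end{enumerate}
\end{THM}

Part ii) covers every smooth member of these eight families. In particular it covers all $X$ with $\HH^3(X)=0$, for which $\MI_X(k)$ is described by monads in \cite{Fae}. The proof uses the rationality of $X$. We have not decided whether $\MI_X(k)$ is reducible for large $k$ in the other nine families.

For $X=\p^3$, Theorem \ref{B} contradicts the irreducibility theorem of \cite{Tik1,Tik2} and the dimension statement of \cite{JV}. We have not located the source of the disagreement in those papers. The construction on $\p^3$ is explicit and can be checked on its own, see Remark \ref{2024}.

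\medskip

Section \ref{basic} contains preliminaries and the upper bound. In Section \ref{P3} we build large families on $\p^3$ from arrangements of planes. In Section \ref{links} we carry them along Sarkisov links. Section \ref{hyper} treats the hyperelliptic threefolds.

\section{Basic facts about instantons and their degenerations}\label{basic}

\subsection{Notation and conventions}

Put $q=\lfloor i_X/2\rfloor$. For a vector bundle $V$ we write $V^\vee=V^*\otimes\omega_X$. For a Cohen-Macaulay sheaf $M$ of dimension $2$ we write $M^\vee=\EExt^1(M,\omega_X)$. A sheaf is \emph{acyclic} if all its cohomology vanishes. Constants in $O(\cdot)$ depend only on $X$.

A rank-$2$ bundle $F$ with determinant $\omega_X$ is an instanton if and only if it is acyclic and $\HH^0(F(q))=0$. By \cite[Lemma 1.1]{Fae} and Riemann-Roch, an instanton of charge $k$ satisfies, for $t\ge0$:
\begin{equation}\label{van}
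\HH^1(F(-t))=\HH^2(F(t))=0,\qquad \chi(F(t))=\tfrac13H_X^3t^3-kt+O(t).
\end{equation}
Moreover $\ext^1(F,F)=\delta+\ext^2(F,F)$. We call $F$ \emph{unobstructed} if $\Ext^2(F,F)=0$.

\begin{lem}\label{free}
Let $F$ be a sheaf of rank $2$ and homological dimension at most $1$, with $c_1(F)=K_X$ and $\chi(F)=0$. If $F$ is locally free off a finite set, then it is locally free.
\end{lem}

\begin{proof}
The sheaf $F$ is reflexive, so $\HHom(F,\omega_X)\simeq F$. Serre duality then shows that $\EExt^1(F,\omega_X)$ has length $2\chi(F)=0$.
\end{proof}

\subsection{Upper bound on the dimension}

\begin{proof}[Proof of Theorem \ref{B}, part i)]
Let $F$ be an instanton of charge $k$. Take $0\ne s_1\in\HH^0(F(t_1))$ with $t_1$ minimal, so that $t_1\geq 1$ and $s_1$ vanishes on no surface. By \eqref{van} there is $t=O(\sqrt k)$ with $\hh^0(F(t))>\hh^0(\OO_X(t))$. So $t\ge t_1$, and some $s_2\in\HH^0(F(t))$ has $s_1\wedge s_2\ne0$. With $V=\OO_X(-t_1)\oplus\OO_X(-t)$ we get dual sequences:
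\[
0\to V\to F\to\sL\to0,\qquad 0\to F\to V^\vee\to\sL^\vee\to0.
\]
The second one gives $\HH^0(\sL^\vee(-t))=0$.

We claim that $\HH^2(F\otimes F(j))=0$ for $j=4t+6$. By \eqref{van}, this group injects into $\HH^2(\sL\otimes F(j))$. The dual of the latter is $\Hom(F(j),\sL^\vee)$, which equals $\Hom(\sL(j),\sL^\vee)$ because $\Hom(V(j),\sL^\vee)=0$.

Suppose that $w:\sL(j)\to\sL^\vee$ is non-zero. It is killed by $s_1\wedge s_2$, a form of degree at most $2t$. Multiply $w$ by the irreducible factors of this form, one at a time. We reach a non-zero map $\sL(j-e)\to\sL^\vee$ killed by the equation of an integral surface $S\in|sH_X|$, with $e+s\le2t$. This amounts to a non-zero pairing:
\[
P\otimes P(j-e)\to\omega_S=\OO_S(s-i_X),\qquad P=(\sL\otimes\OO_S)/\text{torsion}.
\]
The sheaf $P$ has rank one, since $s_1$ does not vanish on $S$.

Take a resolution $\rho:\tilde S\to S$ on which $\rho^*P/\text{torsion}$ is a line bundle $\tilde P$, and put $H=\rho^*H_X$. The pairing gives an effective divisor $\Delta\sim(s+e-i_X-j)H-2\tilde P$. We may assume that its support has simple normal crossings. Then:
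\[
W:=K_{\tilde S}-\tilde P-tH-\lfloor\Delta/2\rfloor\equiv K_{\tilde S}+\{\Delta/2\}+aH,\qquad a\ge3.
\]
By Kawamata-Viehweg vanishing, $\chi(W-mH)=\hh^0(W-mH)$ for $m=0,1,2$. The left side is a polynomial of degree $2$ in $m$, so one of these three numbers is non-zero. Hence $\HH^0(W)\ne0$. This gives a non-zero map $P(t)\to\rho_*\omega_{\tilde S}\subset\omega_S$, and so a non-zero section of $\sL^\vee(-t)$. This contradiction proves the claim.

Now let $S'$ be general in $|H_X|$, so that $F|_{S'}\subset V^\vee|_{S'}$. For $|n|\le j$, this inclusion and Serre duality bound $\hh^0$ and $\hh^2$ of $F\otimes F(n)|_{S'}$ by $O(k)$. The Euler characteristic is also $O(k)$, hence so is $\hh^1$. Therefore:
\[
\hh^2(F\otimes F(n-1))\le\hh^2(F\otimes F(n))+O(k).
\]
Descending from $n=j$, we obtain $\ext^2(F,F)=\hh^2(F\otimes F(i_X))=O(k^{3/2})$.
\end{proof}

\subsection{Degenerate instantons}

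We will find large families near sheaves that are singular along a curve. Such elementary transformations are used, for curves of low genus, in \cite{BF14,Fae,JMT}.

\begin{dfn}
A \emph{degenerate instanton} is the kernel $G$ of a surjection $\varphi:F\to T$. Here $F$ is an acyclic rank-$2$ bundle with determinant $\omega_X$, and $T$ is an acyclic line bundle on a nodal, possibly disconnected, curve $C\subset X$.

We say that $G$ has \emph{order} $d$ if it is the central fibre of a flat family $(G_s)$ over a smooth irreducible pointed variety $(S,0)$ such that:
\begin{enumerate}[i)]
\item the general $G_s$ is locally free;
\item the set of $s$ for which $G_s$ is singular at all points of $C$ has codimension at least $d$.
\end{enumerate}
\end{dfn}

\begin{lem}\label{bounds}
Let $G$ be a degenerate instanton of order $d$ with $\HH^0(G(q))=0$. Put $k=c_2(F(q))+\deg C$. Then $\MI_X(k)$ has a component whose dimension lies between $d$ and $4\hh^1(\OO_C)+b\deg C$, where $b$ depends only on $X$ and $F$.
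\end{lem}

\begin{proof}
The sheaf $G$ is slope-stable and acyclic, so the general $G_s$ is an instanton of charge $k$. The map from $S$ to the moduli space of stable sheaves has a fibre of codimension at least $d$. So a component containing its image has dimension between $d$ and $\ext^1(G,G)$. We have:
\[
\ext^1(G,G)\le\ext^1(F,F)+\hh^0(F^*\otimes T)+\hh^1(F^\vee\otimes T)+\hh^1(\OO_C)+\hh^0(\cN_C).
\]
Write $F^*$ and the tangent bundle $T_X$ as subbundles of $\OO_X(j)^r$, and $F^\vee$ as a quotient of $\OO_X(-j)^r$. Since $\hh^0(T(j))=\hh^1(T(-j))=j\deg C$, the second and third terms are at most $rj\deg C$. Finally:
\[
\hh^0(\cN_C)\le\hh^0(T_X|_C)+\ext^1(\Omega_C,\OO_C)\le r(j+1)\deg C+3\deg C+3\hh^1(\OO_C).\qedhere
\]
\end{proof}

\section{Even instantons on projective space}\label{P3}

The goal of this section is the following result.

\begin{prop}\label{seed}
For each $N\ge4$ there is a degenerate instanton $G_N$ of order $\binom{N+1}{3}$ on $\p^3$, with $F=\OO(-2)^2$ and $C$ a complete intersection of type $(N,N-2)$.
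\end{prop}

We use a $2$-torsion sheaf on a singular surface, as in the theory of even sets of nodes \cite{CC}. We also use the fact, going back to Barth \cite{Bar}, that the monad equation becomes linear once half of the data is fixed.

\subsection{An acyclic sheaf on an arrangement of planes}

Take linear forms $x_1,\dots,x_N$, any four of which are independent. Let $S_i$ be the plane $x_i=0$. Set $L_{ij}=S_i\cap S_j$, $f=\prod x_i$ and $\Sigma=\{f=0\}$. Define:
\[
\sM=\Big\{(s_i)\in\bigoplus\OO_{S_i}\ \Big|\ s_i+s_j=0\text{ on }L_{ij}\text{ for all }i\ne j\Big\},\qquad M=\sM(N-3).
\]
The sheaf $\sM$ is Cohen-Macaulay by the depth lemma. Off the triple points, it is a line bundle on $\Sigma$ with trivial square. Since $\omega_\Sigma=\OO_\Sigma(N-4)$, we get:
\[
M^\vee\simeq\sM(-1)=M(2-N).
\]
Writing $1_i$ for the unit of $\OO_{S_i}$, we have sections:
\[
e_{ij}=\frac f{x_ix_j}(1_i-1_j)\in\HH^0(M(1)),\qquad b_i=\frac f{x_i}1_i\in\HH^0(M(2)).
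\]
They satisfy:
\begin{equation}\label{rel}
e_{ji}=-e_{ij},\qquad x_je_{ij}=b_i.
\end{equation}

A local section of $\sM$ vanishes at the triple points, where $s_i=-s_j=s_l=-s_i$. Each $L_{ij}$ contains $N-2$ of these points. So restriction to the lines gives:
\[
0\to\bigoplus_i\OO_{S_i}(-2)\to M\to\bigoplus_{i<j}\OO_{L_{ij}}(-1)\to0,
\]
where the $b_i$ generate the kernel and the $e_{ij}$ generate the quotient. Hence $M$ is acyclic, and so is $M^\vee$ by duality.

Further, $\HH^2(M(-1))$ is dual to $\HH^0(\sM)=0$. So $M(1)$ is $0$-regular. With $A=\HH^0(M(1))\otimes\OO(-1)$ we obtain a vector bundle $B$ and exact sequences:
\begin{equation}\label{res}
0\to B\xrightarrow{\Phi}A\to M\to0,\qquad 0\to A^\vee\xrightarrow{\Phi^\tra}B^\vee\to M^\vee\to0.
\end{equation}
The first one shows that $B(2)$ is $0$-regular. Then $B\otimes B(4)$ is $0$-regular too, so $\Ext^1(B^\vee,B)=0$.

\begin{lem}\label{lift}
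Let $u$ be a form of degree $N-2$. The map $u:M^\vee\to M$ lifts to a map $\Xi_u:B^\vee\to A$, linear in $u$, with $\Xi_u\Phi^\tra=\Phi\,\Xi_u^\tra$.
\end{lem}

\begin{proof}
Since $\Ext^1(B^\vee,B)=0$, there is a lift $U$ of $u$. Then $U\Phi^\tra=\Phi U'$ for some $U':A^\vee\to B$. Transposing, we see that $U'^\tra$ also induces a map $M^\vee\to M$. At a smooth point of $\Sigma$ we can write $\Phi=\mathrm{diag}(f,1,\dots,1)$, and the two induced maps are $U_{11}$ and $U'_{11}$. These are equal, so $U'^\tra$ lifts $u$. Take $\Xi_u=(U+U'^\tra)/2$ for $u$ in a basis, and extend linearly.
\end{proof}

\subsection{Two sections with vanishing exterior product}

Let $h$ be a general linear form. Define two sections of $M(2)$:
\[
\alpha=h\sum_{i<j}(i-j)e_{ij},\qquad \beta=\sum_lb_l.
\]
Lift them to maps $\tilde\alpha,\tilde\beta:\OO(-2)\to A$.

\begin{lem}\label{wedge}
The sections $\alpha,\beta$ generate $M(2)$ off a finite set. Moreover, there is $\Theta:B^\vee\to A$ with:
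\[
\Theta\Phi^\tra-\Phi\Theta^\tra+\tilde\alpha\tilde\beta^\tra-\tilde\beta\tilde\alpha^\tra=0.
\]
\end{lem}

\begin{proof}
The section $\beta$ generates off the lines $L_{ij}$. The section $\alpha$ generates at a general point of each of these lines.

Now we compute in the exterior square of the graded module $\HH^0_*(M)$ over the polynomial ring. By \eqref{rel} we have $e_{ij}\wedge b_i=e_{ij}\wedge b_j=0$. For distinct $i,j,l$ we have:
\[
e_{ij}\wedge b_l=x_ie_{ij}\wedge e_{li}=-b_j\wedge e_{li}=e_{li}\wedge b_j.
\]
So $e_{ij}\wedge b_l$ is invariant under cyclic permutations of the indices, and:
\[
\alpha\wedge\beta=h\sum_{i<j<l}\big((i-j)+(j-l)+(l-i)\big)\,e_{ij}\wedge b_l=0.
\]
By regularity, $\HH^0_*(M)=\HH^0_*(A)/\HH^0_*(B)$. Hence $\tilde\alpha\wedge\tilde\beta$ is the image of an element of $\HH^0(A\otimes B(4))=\Hom(B^\vee,A)$. Up to sign, this element is $\Theta$.
\end{proof}

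\subsection{The family of monads}

\begin{proof}[Proof of Proposition \ref{seed}]
For $(u,t)\in\HH^0(\OO(N-2))\times\C$, put $\Xi=\Xi_u+t\Theta$. By the two lemmas, we have a complex:
\begin{equation}\label{monad}
A^\vee\xrightarrow{\ (\Phi^\tra,\,-\Xi^\tra,\,t\tilde\beta^\tra,\,-t\tilde\alpha^\tra)\ }B^\vee\oplus B\oplus\OO(-2)^2\xrightarrow{\ (\Xi,\,\Phi,\,\tilde\alpha,\,\tilde\beta)\ }A.
\end{equation}

Let $u$ be general. Then $C_u=\Sigma\cap\{u=0\}$ is a nodal curve. It avoids the triple points and the finite set of Lemma \ref{wedge}. The cokernel $T_u$ of $u:M^\vee\to M$ is an acyclic line bundle on $C_u$, and $(\alpha,\beta):\OO(-2)^2\to T_u$ is onto.

For $t=0$, the subcomplex $A^\vee\to B^\vee\oplus B\to A$ is the cone of a map between the resolutions \eqref{res} which lifts $u$. So it resolves $T_u$. Hence \eqref{monad} has cohomology only in the middle, and this cohomology is the degenerate instanton $\ker(\OO(-2)^2\to T_u)$.

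Fix a general $u_0$, and let $G_N$ be this sheaf for $u=u_0$. For $(u,t)$ near $(u_0,0)$, the right map stays surjective and the left map stays injective as a map of sheaves. We get a flat family of deformations of $G_N$. For $t\ne0$, the left map is the transpose of the right one, up to an isomorphism of the middle term. It is therefore injective on fibres, and the cohomology is locally free.

So the only members singular along all of $C_{u_0}$ are those with $t=0$ and $u\in\C u_0$. They have codimension $\hh^0(\OO(N-2))=\binom{N+1}3$.
\end{proof}

\begin{rmk}\label{2024}
Since $\HH^0(M^\vee(2))=0$ for $N\ge4$, the sections $\alpha,\beta$ stay independent on $C_u$. So $\HH^0(G_N(2))=0$, and Lemma \ref{bounds} applies. For $N=46$ we find a component of $\MI_{\p^3}(2024)$ of dimension at least $16215$, whereas $\delta=16189$.
\end{rmk}

\section{Instanton bundles on rational Fano threefolds}\label{links}

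Here we prove part ii) of Theorem \ref{B}.

\subsection{Geometry of the links}

Let $Q$ be the smooth quadric threefold. We use Sarkisov links of the form:
\[
Y\xleftarrow{\ \sigma\ }Y'\dashrightarrow X'\xrightarrow{\ \tau\ }X.
\]
The maps $\sigma$ and $\tau$ are the blow-ups of smooth connected curves $\Gamma\subset Y$ and $\Lambda\subset X$, with exceptional divisors $D$ and $\Delta$. We use the same letters for strict transforms. Every smooth $X$ of the following types admits such a link, with:
\[
H_X=aH_Y-eD,\qquad H_Y=bH_X-e\Delta.
\]
Curves are listed by degree and genus.
\[
\begin{array}{c|c|c|c|c}
Y&\Gamma&X&\Lambda&(a,b,e)\\ \hline\hline
\p^3&(6,3)&\p^3&(6,3)&(3,3,1)\\
\p^3&(5,1)&Q&(5,1)&(3,2,1)\\
\p^3&(4,0)&i_X=2,\ H_X^3=5&\text{conic}&(3,1,1)\\
\p^3&(5,2)&i_X=2,\ H_X^3=4&\text{line}&(3,1,1)\\ \hline
\p^3&(7,3)&g_X=9&\text{line}&(7,1,2)\\
Q&(7,2)&g_X=10&\text{line}&(5,1,2)\\
Q&(6,0)&g_X=12&\text{conic}&(5,1,2)\\
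Q&(10,7)&g_X=7&\text{conic}&(8,2,3)
\end{array}
\]
In the first four rows $Y'=X'$. These are the threefolds 2.12, 2.17, 2.22 and 2.19 of \cite{MM}. In the last four rows $\Lambda$ is general and the middle map is a flop over the anticanonical model, see \cite[\S\S4.3, 4.4]{IP} and \cite{Tak}.

We call \emph{test curves} the flopping curves of $Y'$ and the strict transforms in $Y'$ of the fibres of $\Delta\to\Lambda$. For a test curve $\gamma$ put $\epsilon=-K_{Y'}\cdot\gamma$. This is $0$ in the first case and $1$ in the second.

\begin{lem}\label{test}
A test curve is either a fibre of $\sigma$, or is mapped by $\sigma$ isomorphically onto a smooth rational curve of degree at most $3$.
\end{lem}

\begin{proof}
The transform of a general fibre has $H_Y$-degree $e$. By specialization, all test curves with $\epsilon=1$ have degree at most $e$.

A flopping curve of $X'$ is contracted by the projection from the span of $\Lambda$. Its birational image in $X$ lies, together with $\Lambda$, in a plane if $\Lambda$ is a line, and in a $\p^3$ if $\Lambda$ is a conic. In these rows $X$ is cut out by quadrics and contains no plane or quadric surface. So this image has degree $n\le2$. The $H_Y$-degree of the curve is $(b-e)n=-n$. Intersection numbers change sign under the flop \cite{Kol}, so the flopping curves of $Y'$ have degree at most $2$.

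Thus test curves have degree at most $2$ over $\p^3$ and at most $3$ over $Q$. None dominates $\Gamma$. Integral curves of these degrees are smooth and rational, since $Q$ contains no plane cubic.
\end{proof}

\subsection{Transforming the split bundle}

Put $F=\OO(-2)^2$ if $Y=\p^3$, and $F=\OO(-1)\oplus\OO(-2)$ if $Y=Q$. For a rank-one subsheaf $K\subset F|_\Gamma$, define $F_K$ by:
\[
\sigma^*F\subset F_K\subset\sigma^*F(D),\qquad F_K/\sigma^*F=\sigma^*K\otimes\OO_D(D).
\]
This sheaf is acyclic. If $K$ is a subbundle, then $F_K$ is a bundle with determinant $\omega_{Y'}$, and it restricts to $\OO\oplus\OO(-1)$ on the fibres of $\sigma$.

\begin{dfn}
A line subbundle $K\subset F|_\Gamma$ is \emph{admissible} if:
\begin{enumerate}[(a)]
\item $\HH^1(K^{-1}\otimes F|_\Gamma/K)=0$;
\item $F_K|_\gamma\simeq\OO_{\p^1}\oplus\OO_{\p^1}(-\epsilon)$ for every test curve $\gamma$;
\item for a general test curve $\gamma$ with $\epsilon=1$ and each $y\in\gamma\cap D$, the non-zero section of $F_K|_\gamma$ does not vanish at $y$ as a section of $\sigma^*F(D)|_\gamma$; if $Y=Q$, we also ask that $K\ne\OO(-1)$ at $\sigma(y)$.
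\end{enumerate}
\end{dfn}

Let $K$ be admissible. A bundle which is trivial on the flopping curves is pulled back from the anticanonical model, cf.\ \cite[\S3.5]{VdB}. So $F_K$ may be viewed as an acyclic bundle on $X'$, of type $\OO\oplus\OO(-1)$ on all fibres of $\Delta\to\Lambda$. Let $\lambda\subset F_K|_\Delta$ be the line subbundle formed by the trivial summands.

The kernel of $F_K\to F_K|_\Delta/\lambda$ is trivial on these fibres. So it is $\tau^*F_X$ for a bundle $F_X$ on $X$. We have $\det F_X=\omega_X$ and $\mathbf R\tau_*F_K=F_X$. In particular $F_X$ is acyclic.

\begin{lem}\label{adm}
In each row there is an admissible $K$ with $\HH^0(F_X(q))=0$. In the second row there is also one with $F_X\simeq\OO_Q(-1)\oplus\OO_Q(-2)$.
\end{lem}

\begin{proof}
Fix a line bundle $K$ of very negative degree and take a general map $K\to F|_\Gamma$. It is a subbundle satisfying (a). Also, $\Hom(K,F|_\Gamma)$ surjects onto $\Hom(K|_Z,F|_Z)$ for all $Z\subset\Gamma$ of length at most $9$.

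Let $\gamma\simeq\p^1$ be a test curve which is not a fibre of $\sigma$. By Lemma \ref{test}, $Z=\gamma\cap D$ embeds in $\Gamma$ and has length $m\le9$. The bundle $V=\sigma^*F|_\gamma$ has degree $-m-\epsilon$, and both its summands are negative. The line subbundles of $V|_Z$ form a variety of dimension $m$.

The sections of $F_K|_\gamma\otimes\OO_{\p^1}(-n)$ are the sections $s$ of $V\otimes\OO_{\p^1}(m-n)$ with $s|_Z\in K$. Let $z$ be the length of the largest subscheme of $Z$ on which $s\neq 0$ vanishes. Then $s$ determines $K|_Z$ up to $z$ parameters. So the subbundles $K|_Z$ admitting such an $s$ form a set of dimension at most:
\[
\hh^0(V\otimes\OO_{\p^1}(m-n-z))-1+z\le\max(m+1-2n-z-\epsilon,\ m-n-1).
\]
Taking $n=1$, we see that (b) fails for $\gamma$ in codimension at least $1+\epsilon$. The test curves with given $\epsilon$ form a family of dimension at most $\epsilon$, so (b) holds. Taking $n=0$, $\epsilon=1$ and $z\ge1$ gives the first part of (c) for one fixed $\gamma$, and then for a general one by openness. The second part of (c) is clear.

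If $i_X=1$, then $\HH^0(F_X)=0$ by acyclicity. In the first four rows, the class $qH_X-2H_Y=(q-2b)H_X+2\Delta$ is not effective. Also $\sigma^*K\otimes\OO_D(D+qH_X)$ has no sections, since $K$ is very negative. Hence $\HH^0(F_X(q))=0$.

For the last statement, let $P$ be a general line bundle of degree $2$ on the elliptic quintic $\Gamma$. Let $K$ be the kernel of the evaluation $\OO_\Gamma(-2)^2\to P(-2)$. Then (a) holds. The test curves are trisecant lines. A failure of (b) would put $Z$, of length $3$, in a divisor of $|P|$, which is impossible. A failure of (c) would give $Z-y\in|P|$, which does not happen for fixed $\gamma$ and general $P$. So $K$ is admissible.

The cohomology of $F_X(1)$ is the kernel and cokernel of:
\[
\C^8=\HH^0(\OO_{\p^3}(1))^2\to\HH^0(P(1))=\C^7.
\]
So $F_X(1)$ has a non-zero section, and $c_2(F_X(1))=1-\chi(F_X(1))=0$. This section vanishes on no surface, because $\HH^0(F_X)=0$. Hence it vanishes nowhere, and $F_X$ splits.
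\end{proof}

\subsection{Transforming degenerate instantons}

\begin{prop}\label{transport}
Let $K$ be admissible and $n\ge0$. Let $G=\ker(F\to T)$ be a degenerate instanton of order $d$ on $Y$, with curve $C$. Then $X$ carries a degenerate instanton $\ker(F_X\to T')$ of order $d$. Its curve has degree $a\deg C+en$ and is isomorphic to the disjoint union of $C$ and $n$ copies of $\p^1$.
\end{prop}

\begin{proof}\setcounter{step}{0}
Let $\Delta^\circ\subset\Delta$ be the union of the fibres over a dense open subset of $\Lambda$. We choose it so that these fibres satisfy (c), avoid the flopping curves, and are not contained in $D$.

\begin{step}[\it Moving the curve]
Replace $G$ by a general translate under $\mathrm{Aut}^0(Y)$. By Kleiman's theorem, $C$ avoids $\Gamma$ and the images of the flopping curves, so we can view it in $X'$. It meets $\Delta$ transversally, at general points of $\Delta^\circ$.

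No fibre of $\tau$ contains two points of $C$. Indeed, the pairs of distinct points on a common fibre form a set of dimension $3$, while $C\times C$ has dimension $2$. The group is transitive on the $6$-dimensional set of pairs of distinct points, except that on $Q$ the pairs lying on a line of $Q$ form an orbit of dimension $5$. On $Q$ the fibres are conics or twisted cubics, so they contribute dimension at most $2$ to that orbit. As $3+2<6$ and $2+2<5$, Kleiman's theorem applies again. So $\tau$ embeds $C$.

Next, compose $\varphi:F\to T$ with a general automorphism of $F$. Then $\varphi(\lambda_y)\ne0$ at all $y\in C\cap\Delta$. This is clear on $\p^3$. On $Q$, condition (c) shows that $\lambda_y\ne\OO(-1)_y$, and $\mathrm{Aut}(F)$ is transitive on the other lines of $F_y$.
\end{step}

\begin{step}[\it Adding fibres of $\sigma$]
Take general points $p_1,\dots,p_n\in\Gamma$, and put $f_i=\sigma^{-1}(p_i)$. Each test curve meets only finitely many fibres of $\sigma$. So the $f_i$ avoid the flopping curves, they meet $\Delta$ inside $\Delta^\circ$, and the curves $\tau(C),\tau(f_1),\dots,\tau(f_n)$ are disjoint. Each $\tau(f_i)$ is a birational image of $f_i$ of degree $e$. It is smooth, because a threefold of genus $7$ contains no plane cubic. So $\tau$ embeds $C'=C\sqcup\bigsqcup f_i$.

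Put $K'=K(-\sum p_i)$. Then $F_K/F_{K'}=\bigoplus\OO_{f_i}(D)$ is acyclic. Let $T'$ be its direct sum with $T$. By (c), the surjection $F_K\to T'$ is non-zero on $\lambda$ at the points of $f_i\cap\Delta$ as well. Since $\lambda$ is the image of $\tau^*F_X$, the map $F_X\to\tau_*T'$ is onto. Its kernel $G_X$ is a degenerate instanton, and:
\[
G_X=\mathbf R\tau_*G',\qquad G'=\ker(F_K\to T').
\]
\end{step}

\begin{step}[\it Transforming the family]
Let $(G_s)_{s\in S}$ be a family showing that $G$ has order $d$. We shrink the base whenever needed. By (a), the relative Quot scheme $S'$ of subsheaves of $G_s|_\Gamma$ is smooth over $S$ at $K'$. Again by (a), the line bundle $K'^{-1}\otimes F|_\Gamma/K$ has a section vanishing at none of the $p_i$. A deformation of $K'$ in such a direction is a subbundle.

The construction of $F_K$, applied to the pairs parametrized by $S'$, gives a flat deformation of $G'$ on $Y'$ whose general member is locally free. Near the flopping curves this family is a bundle, trivial on these curves. So it passes to $X'$. Since $\mathbf R\tau_*G'$ is a sheaf, base change shows that the direct images form a flat deformation of $G_X$.

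Its general member is locally free off $\Lambda$. It is also locally free at some point of $\Lambda$, because the splitting $\OO\oplus\OO(-1)$ persists near a fibre of $\tau$ that avoids $C'$. By Lemma \ref{free} it is locally free.

Finally, a member which is singular along all of $\tau(C')$ comes from a sheaf $G_s$ which is singular along all of $C$. As $S'\to S$ is smooth, such members have codimension at least $d$.\qedhere
\end{step}
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}, part ii)]
Fix an admissible $K$ with $\HH^0(F_X(q))=0$, and put $k_0=c_2(F_X(q))$. In the first five rows, apply Proposition \ref{transport} to $G_N$. We get stable degenerate instantons of charge:
\[
k_0+aN(N-2)+en,\qquad n\ge0.
\]
In the last three rows, first pass from $\p^3$ to $Q$, using the split bundle of Lemma \ref{adm} and adding $n_1\in\{0,1,2\}$ fibres. Then pass to $X$. The charge is:
\[
k_0+a(3N(N-2)+n_1)+en,\qquad n\ge0.
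\]
The integers $a$ and $e$ are coprime, and $N(N-2)$ has the parity of $N$. So there is $c_1$ such that, for all $N\ge4$, every $k\ge c_1N^2$ is reached from $G_N$ or from $G_{N+1}$.

The curve of $G_N$ has $\hh^1(\OO_C)=1+N(N-2)(N-3)$. By Lemma \ref{bounds}, for every $N\geq 4$ with $k^{1/3}\le N\le(k/c_1)^{1/2}$, the space $\MI_X(k)$ has a component of dimension between $\binom{N+1}3$ and $c_2N^3$. Here $c_2$ depends only on $X$.

The largest such $N$ gives dimension at least $ck^{3/2}$. If $N$ runs through a geometric progression with a large enough fixed ratio, these intervals are disjoint. This gives at least $c\log k$ different dimensions.
\end{proof}

\section{Odd instanton bundles on hyperelliptic threefolds}\label{hyper}

Here $X$ is a double cover $\pi:X\to W$ with equation $y^2=f$, branched along a smooth surface $\Sigma$. We have $\deg f=2r$, with $r=3$ for $W=\p^3$ and $r=2$ for $W=Q$.

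Let $C\subset X$ be a locally complete intersection curve of degree $k$, with $\omega_C\simeq\OO_C$ and $\hh^0(\OO_C)=1$. The Hartshorne-Serre correspondence gives a bundle $F$ fitting into:
\begin{equation}\label{serre}
0\to\OO_X(-1)\to F\to\sI_C\to0.
\end{equation}
It is an instanton of charge $k$. Tensoring \eqref{serre} by $F(1)$, and using \eqref{van} and $F(1)|_C\simeq\cN_C$, we see that $F$ is unobstructed if $\HH^1(\cN_C)=0$.

\subsection{Lines and conics}

The lines of $X$ form a family of dimension one, see \cite{IP} and \cite[\S2]{BF11}. The ramification surface is of general type, so we can fix a line $L$ not contained in it. Then $\cN_L$ injects into $\OO_L(1)^3$, so it is $\OO\oplus\OO(-1)$ or $\OO(1)\oplus\OO(-2)$. In the second case the summand $\OO(1)$ defines a double line $L_2\subset X$, which $\pi$ embeds as a plane conic. Conditions on $L_2$ are to be ignored in the first case.

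\begin{lem}\label{conics}
The threefold $X$ is covered by curves with trivial normal bundle which $\pi$ maps isomorphically onto smooth conics.
\end{lem}

\begin{proof}
Fix a smooth conic in $W$. Take a form $p$ of degree $r$ and a form $f'\equiv p^2$ modulo the ideal of the conic, both general. In $y^2=f'$, consider the curve $y=p$ over the conic. Up to twist, its normal bundle is the syzygy bundle of three general binary forms of degrees $(10,8,6)$ or $(6,6,4)$. This bundle is balanced, so the normal bundle is trivial. The lemma follows for general $f$.

Now specialize to $X$, with curves passing through a point that tends to a general point of $X$. Lines do not cover $X$. So the limit is a free map $\p^1\to X$ of degree $2$, birational onto its image. We must exclude that it is a double cover of a line $\ell\subset W$.

In that case $f|_\ell=a^2b$, where $b$ is quadratic with distinct roots. This condition has codimension $r-1$, and the lines of $W$ depend on $r+1$ parameters. So double covers of lines form a family of relative dimension at least $2$ over the space of forms. The space of all maps is smooth of relative dimension $2$ at a free map. Hence all nearby maps would be double covers of lines, a contradiction.
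\end{proof}

We fix an irreducible covering family of such curves and call them \emph{conics}. A general conic avoids any given curve.

\subsection{Instantons of charge at most three}

\begin{prop}\label{low}
For $k\le3$, the space $\MI_X(k)$ is non-empty exactly when $W=\p^3$ and $k=3$, or $W=Q$ and $k=2$.
\end{prop}

\begin{proof}
An instanton of charge $k\le3$ has $\hh^0(F(1))\ge\chi(F(1))=g_X+3-k>0$. So it fits into \eqref{serre}, with $\omega_C\simeq\OO_C$ and $\hh^0(\sI_C(1))\ge g_X+2-k$. The curve $C$ is non-empty by stability, and it is not a line. So $k\ge2$.

If $k=g_X$, then $C$ lies in a complete intersection $D$ of two hyperplane sections. The curve $D$ has degree $2g_X-2$, and $\omega_D\simeq\OO_D(1)$. For $g_X=2$ we get $C=D$, which is absurd. For $g_X=3$, the curve $C$ is linked in $D$ to a line $L'$, and $\sI_{L',D}\simeq\omega_C\otimes\omega_D^{-1}\simeq\OO_C(-1)$. Then $\sI_{L'}(1)$ is globally generated. This is absurd too, because the linear forms vanishing on $L'$ cut out $\pi^{-1}(\pi(L'))$.

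For $W=Q$, the pull-back of the spinor bundle is an instanton of charge $2$.

It remains to find, for $W=\p^3$, a curve which $\pi$ maps isomorphically onto a plane cubic. The closure of the set of ternary sextics $p^2+cc'$, with $p,c,c'$ cubics, is a $\mathrm{GL}_3$-invariant hypersurface \cite{BH}. So the planes $\Pi$ for which $f|_\Pi$ lies in this closure form a non-empty family of dimension at least $2$. For such a plane, the curves $\{c=0,\ y=p\}$ have a flat limit $C_0\subset S_0=\pi^{-1}(\Pi)$, of degree $3$ and with $\chi(\OO_{C_0})=0$.

Suppose that $\pi$ is not an embedding at some generic point of $C_0$. Then the cycle of $C_0$ is the sum of the preimage of a line and a line $L'\subset X$. If $S_0$ were smooth, this cycle would have square $2+2-2=2$, whereas nearby curves have square $0$. So $\Pi$ is tangent to $\Sigma$ and contains $\pi(L')$. The dual surface of $\Sigma$ is birational to $\Sigma$, so it contains only finitely many lines. Hence such planes form a family of dimension at most $1$, and we choose $\Pi$ outside it.

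Now the pure one-dimensional part of $C_0$ has $\chi\le0$ and maps generically isomorphically onto a plane cubic, which has $\chi=0$. So this map is an isomorphism.
\end{proof}

\subsection{Instantons of charge four}

We smooth a curve of genus one with a conic attached. The obstruction calculation is of the kind used by Vakil \cite{Vak} for maps of genus one.

\begin{prop}\label{four}
There is an unobstructed instanton $F$ of charge $4$ such that $F|_L\simeq\OO_L\oplus\OO_L(-1)$ and $\HH^0(F|_Z)=0$, both for $Z=L_2$ and for $Z$ a general conic.
\end{prop}

\begin{proof}\setcounter{step}{0}
Recall that the obstruction space of a map $\nu:C\to X$ from a nodal curve is dual to the kernel of:
\begin{equation}\label{obs}
\HH^0(\nu^*\Omega_X\otimes\omega_C)\to\HH^0(\Omega_C\otimes\omega_C).
\end{equation}

\begin{step}[\it Curves of genus one and degree two]
If $W=Q$, take a line $\ell$ and let $\nu$ be the inclusion of $D=\pi^{-1}(\ell)$. If $W=\p^3$, take a line $\ell$ tangent to $\Sigma$ at a point $z$, and write $f|_\ell=s^2b$ with $s$ linear and $s(z)=0$. Let $D$ be the curve $w^2=b$, and define $\nu:D\to X$ by $y=sw$. In both cases the parameter space is smooth of dimension $3$.

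If $\nu(D)$ contains a general point of $X$, then $D$ is integral and at most nodal. Indeed, there is no line through such a point. A rational curve of degree $2$ through it is free, hence immersed, and this excludes a cusp.

A line bundle of degree $2$ on $D$ has two sections. So any infinitesimal deformation of $\nu$ is again a double cover of a line, with $y$ anti-invariant, and belongs to this family. The expected dimension is $2$. Hence the kernel of \eqref{obs} is spanned by one form $\theta\in\HH^0(\nu^*\Omega_X)$.

For $W=Q$, the form $\theta$ comes from the trivial summand of $\cN_\ell^*$. Its kernel is the orthogonal of $\ell$ in the tangent space of $Q$. For $W=\p^3$ we have $\theta=\pi^*(dh)/s$, where $h$ is the equation of the tangent plane $T_z\Sigma$. This is regular because $\pi^*dh$ vanishes at the point over $z$.
\end{step}

\begin{step}[\it Attaching a conic]
Attach a conic $R$ to $D$ at a point $x$ off the ramification surface. The maps $D\cup R\to X$ so obtained form a smooth space $\sW$ of dimension $4$. It is the locus of stable maps where the new node persists.

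A section on the left of \eqref{obs} vanishes on $R$, because $R$ is free. So an element of the kernel is a multiple of $\theta$. The image of $\theta$ is a torsion element at the node, with coefficient:
\[
v=\theta(T_xR).
\]
This computation holds over any base. So on $\sW$ the obstruction space is non-zero exactly along the scheme $v=0$.

We look for a smooth point of $\{v=0\}$ where $D\cup R$ avoids $L$ and $\ell$ is not in the plane $\Pi$ of $\pi(R)$. For $W=\p^3$, we also ask that $z$ lies neither in $\Pi$ nor in the plane of $\pi(L_2)$. Take the pair $(R,x)$ general.

For $W=Q$, the direction $T_xR$ is not isotropic. So $v$ has two simple zeros on the conic of lines through $\pi(x)$. At most one of these two lines meets $\pi(L)$, and neither lies in $\Pi$.

For $W=\p^3$, the choices of $z$ form the polar curve $P=\{z\in\Sigma\mid\pi(x)\in T_z\Sigma\}$. It is a smooth complete intersection of type $(6,5)$. On $P$, the function $v$ is a section of $\OO_P(5)$, of degree $150$. It vanishes when $T_z\Sigma$ contains the tangent line to $\pi(R)$ at $\pi(x)$.

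At a zero with $T_z\Sigma\ne\Pi$, the function $h|_R$ vanishes to order exactly $2$. Moving $x$ along $R$, with $R$ and $z$ fixed, is then a tangent vector to $\sW$ on which $dv\ne0$. So $\{v=0\}$ is smooth there. By generic smoothness over the space of pairs $(R,x)$, these zeros are simple on $P$.

The zeros with $T_z\Sigma=\Pi$ are the singular points of the reduced plane sextic $\Sigma\cap\Pi$. They lie off the tangent line, since $x$ is general on $R$. So their multiplicities are their Milnor numbers, whose sum is at most $25$. Hence there are at least $125$ zeros of the first kind. At most $90$ of them lie in $\Pi$, in the plane of $\pi(L_2)$, or in the plane spanned by $\pi(x)$ and $\pi(L)$. Any other zero will do.
\end{step}

\begin{step}[\it Smoothing]
At the chosen point, the space of stable maps is the zero locus of one function $\kappa$ on a smooth germ of dimension $5$. It contains the smooth hypersurface $\sW=\{t=0\}$, so $\kappa=t\tilde v$. Along $\sW$ we have $d\kappa=\tilde v\,dt$. Thus $\tilde v|_\sW$ and $v$ generate the same ideal.

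Therefore $\{\tilde v=0\}$ is smooth and transverse to $\sW$. Its nearby points with $t\ne0$ have $d\kappa\ne0$. They are maps $\nu_t:C_t\to X$ of degree $4$, from integral curves of genus one, with zero obstruction space. The image of $\pi\nu_t$ spans at least a $\p^3$, since this holds at $t=0$. So $\pi\nu_t$ is given by a complete linear system and is an embedding. Hence $\HH^1(\cN_{C_t})=0$, and \eqref{serre} gives an unobstructed instanton $F_t$ of charge $4$.
\end{step}

\begin{step}[\it Restriction to lines and conics]
The curve $C_t$ avoids $L$, so $F_t|_L\simeq\OO_L\oplus\OO_L(-1)$. Let $Z$ be $L_2$ or a general conic. By the trace map, a generator of $\HH^0(\omega_{C_t})$ defines a class in:
\[
\HH^2_{\nu_t(C_t)}(X,\omega_X)=\HH^1(X\setminus\nu_t(C_t),\OO_X(-1)).
\]
Its restriction to $Z$ depends regularly on $t$, including at $t=0$. For $t\ne0$ it is the class of \eqref{serre}. So $\HH^0(F_t|_Z)=0$ if and only if this restriction is non-zero, and it suffices to check that at $t=0$.

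At $t=0$ the generator vanishes on $R$. The class is that of the pull-back of an extension:
\[
0\to\OO_W(-1)\to F_0\to\sI_\ell\to0.
\]
For $W=Q$, the sheaf $F_0$ is the spinor bundle. For $W=\p^3$, it is the cokernel of the map $\OO(-2)\to\OO(-1)^3$ given by the equations of $z$. In this case $F_0$ restricts to $T_{\p^2}(-2)$ on the plane of $\pi(Z)$, since this plane misses $z$. Neither bundle has a non-zero section on the plane conic $\pi(Z)$.\qedhere
\end{step}
\end{proof}

\subsection{Increasing the charge}

The next lemma adapts the induction of \cite{BF14,Fae,CF}.

\begin{lem}\label{ind}
Let $F$ be an unobstructed instanton of charge $k$ with no non-zero sections on a general conic. Let $R$ be a general conic. Alternatively, let $R=L$ and assume that $F|_L\simeq\OO_L\oplus\OO_L(-1)$ and $\HH^0(F|_{L_2})=0$. Then there is an unobstructed instanton of charge $k+\deg R$ with no non-zero sections on a general conic.
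\end{lem}

\begin{proof}
Put $e=\deg R$. Let $T$ be a quotient line bundle of $F|_R$ of degree $-1$, with kernel $K$. The sheaf $G=\ker(F\to T)$ is stable and acyclic. Along $R$ it is locally $\sI_R\oplus\OO_X$. We have $\EExt^1(G,G)\simeq G\otimes T^{-1}\otimes\det\cN_R$, and exact sequences:
\begin{gather*}
0\to\HHom(G,G)\to\HHom(F,F)\to K^{-1}\otimes T\to0,\\
0\to\cN_R\to\EExt^1(G,G)\to\OO_R\to0.
\end{gather*}
Since $K^{-1}\otimes T$ has degree $e-2\geq -1$, the first sequence gives $\HH^2(\HHom(G,G))=0$.

The second gives $\HH^1(\EExt^1(G,G))=0$, unless $R=L$, $\cN_L\simeq\OO(1)\oplus\OO(-2)$, and the section of $K\simeq\OO_L$ lifts to $G|_L$. In that case we get a non-zero section of $G/(\sI_LG+\sI_{L_2}F)$. This sheaf is the quotient of $G/\sI_{L_2}F$ by $(\sI_L/\sI_{L_2})\otimes K\simeq\OO_L(-1)$. So the section lifts to $G/\sI_{L_2}F\subset F|_{L_2}$, contrary to the assumption.

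Thus $\Ext^2(G,G)=0$. The moduli space is smooth at $G$, of dimension $\delta+2e$, where $\delta$ refers to $F$.

A one-parameter deformation of $G$ is, locally along $R$, the cokernel of a map $(x_1,x_2,s):\OO\to\OO^3$. Here $x_1=x_2=0$ is a family of smooth curves. Whether $s$ vanishes identically on this family is an open and closed condition along $R$. If it does, the double duals form a deformation of $F$, and the nearby sheaves are obtained in the same way as $G$. Such sheaves depend on $\delta+e+(e-1)<\delta+2e$ parameters.

So a general deformation of $G$ has only isolated singularities. It is locally free by Lemma \ref{free}. The required vanishings follow by semicontinuity, since $G$ and $F$ agree on a general conic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The cases $i_X\ge2$ are in \cite{Fae}. Let $i_X=1$ and let $H_X$ be very ample. Then $\MI_X(k)$ is empty for $2k<g_X+2$ and non-empty for $k=\lceil g_X/2\rceil+1$, by \cite{BF14,BF11}. For all larger $k$ it contains an unobstructed bundle, by \cite[Main Theorem 1]{CF}.

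Let $X$ be hyperelliptic. Proposition \ref{low} settles $k\le3$, and Proposition \ref{four} settles $k=4$. Lemma \ref{ind} with $R=L$ gives $k=5$. Applying the same lemma repeatedly with conics gives unobstructed instantons for all $k\ge6$.
\end{proof}

\begin{rmk}
We do not know whether $\MI_X(3)$ has a generically smooth component on every smooth sextic double solid.
\end{rmk}

\end{document}
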